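# Subvarieties of the moduli space of curves of level three

Claude

*Autonomous unpublished manuscript*

2026

## Introduction

We consider the moduli space $M_g(n)$ of smooth complex curves of genus $g\ge2$ with a symplectic basis of the $n$-torsion of the Jacobian. It is a fine moduli scheme exactly when $n\ge 3$. We denote by $\lambda$ the determinant of the Hodge bundle, that is, the line bundle of Siegel modular forms of weight one.

Freitag and Salvati Manni [FM] realized the variety of cuboids as a modular surface. They used this to bound the degree of its unibranch curves in terms of their genus. The complete list of curves of genus $\le1$ on that surface has since been announced (see the introduction of [HB]). Behind their estimate stands a general question. Which level forces a modular variety to contain no rational or elliptic curve and, more strongly, only subvarieties of general type? By the conjectures of Lang, this property governs the finiteness of rational points.

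The known answers concern high level, see Nadel [Na] and Hwang and To [HT]. Brunebarbe [Br] proved that all subvarieties of the Siegel variety $A_g(n)$, and hence of $M_g(n)$, are of general type for $n>12g$. Cadorel [Ca] obtained $n>6g$. We show that for curves of large genus, level three is enough.

**Main Theorem.** *Let $n\ge3$ and let $V\subset M_g(n)$ be an irreducible subvariety of positive dimension. Then $V$ is of general type in each of the following cases.*

*(a) $g\ge53$.*

*(b) $g\ge11$ and $n\ge4$.*

*(c) $g\ge5$ and $V$ consists of hyperelliptic curves.*

*In case (a), every curve of geometric genus $\gamma$ in $M_g(n)$ satisfies*
$$\deg\lambda\le\frac{g(19g-43)}{g-52}\,(\gamma-1).$$

The level is best possible, since the curves $y^2=(x-t)(x-a_1)\cdots(x-a_{2g})$ give a rational curve in $M_g(2)$ for every $g$. Together with [Br] we obtain that, *with finitely many exceptions $(g,n)$, all subvarieties of all fine moduli spaces $M_g(n)$ are of general type.* We do not claim that the bounds for $g$ are optimal. We do not treat entire curves, and we obtain nothing new on the existence of perfect cuboids.

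In Sect. 1 we describe what a level structure imposes on a degenerate fibre. It does not make every node thick, and this is the main difficulty.

In Sect. 2 we show that the thin nodes contribute more than usual to the self-intersection of the dualizing sheaf. For this we use Zhang's graph invariant [Zh] and its relation to the Ceresa cycle, due to de Jong and Shokrieh [JS].

In Sect. 3 we bound the same number from above. Over a curve the bound is Miyaoka's orbifold inequality [Mi1]; compare its use by Tan [Ta] to sharpen Vojta's canonical class inequality. We extend it to a base of any dimension by the method of [Mi2].

The two bounds are compared in Sect. 4. The last section contains an application to systems of squares which generalize the Kummer quotient of the box variety.

## 1. Generalities about level structures and dual graphs

From now on $g\ge5$ and $n\ge3$. Let $\overline M_g(n)$ be the normalization of $\overline M_g$ in the function field of $M_g(n)$. This projective variety carries a stable curve which extends the universal curve ([dJ], 2.24).

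Consider a map from a disk to $\overline M_g(n)$ which sends the punctured disk to $M_g(n)$. At a node $e$ of the central fibre, the family has the equation $xy=t^{m_e}$. We call $m_e\ge1$ the *thickness*. The dual graph $\Gamma$ of the central fibre is a metric graph with edge lengths $m_e$. Each vertex $v$ has a genus $g_v$.

We divide the edges into *classes*. Each bridge forms a class by itself. Two other edges are in the same class if they lie on the same circuits. These are the C1-sets of Caporaso and Viviani [CV].

For a class $S$, let $\Gamma_S$ be the graph obtained by contracting all edges outside $S$. A contracted subgraph becomes a vertex which carries the arithmetic genus of the corresponding subcurve. If $S$ is not a bridge and has $l$ edges, then $\Gamma_S$ is a circle with $l$ vertices. Their genera satisfy
$$g_1+\dots+g_l=g-1,\qquad g_i\ge1,$$
since contraction preserves stability.

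**1.1 Lemma.** *Let $S$ be a class which is not a bridge. Then $\sum_{e\in S}m_e$ is divisible by $n$. If the general fibre is hyperelliptic, then $S$ consists of one edge or of two edges of equal length.*

*Proof.* Let $\Delta$ be a component of $\Gamma-S$ and let $v,w$ be the vertices where $S$ is attached to it. An edge of $\Delta$ which separates $v$ from $w$ in $\Delta$ would lie on the same circuits as $S$. So there is no such edge. By Menger's theorem, $v$ and $w$ are joined in $\Delta$ by two paths without a common edge. Doing this in every component, we get two cycles $a,b\in H_1(\Gamma,\mathbb Z)$ with $a_eb_e=1$ for $e\in S$ and $a_eb_e=0$ otherwise.

We lift $a,b$ to homology classes $\tilde a,\tilde b$ of a smooth fibre. The Picard–Lefschetz formula for the monodromy $T$ gives
$$\langle T\tilde a-\tilde a,\tilde b\rangle=\pm\sum_e m_ea_eb_e=\pm\sum_{e\in S}m_e .$$
Since $T\equiv1 \bmod n$, the first statement follows.

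The hyperelliptic involution extends to the stable family and acts as $-1$ on the generalized Jacobian of the central fibre. Hence it preserves $S$ and acts on the circle $\Gamma_S$ as a reflection. It cannot interchange two subcurves of positive genus without common components, so it fixes every vertex of $\Gamma_S$. Therefore $l\le2$, and for $l=2$ it interchanges the two edges. $\square$

For example, in level three a class can consist of three nodes of thickness one. There is no condition on bridges.

## 2. A lower bound for the self-intersection

Let $C$ be a smooth projective curve with a morphism to $\overline M_g(n)$ whose image meets $M_g(n)$. Let $X\to C$ be the induced stable curve and let $\Gamma_t$ be the graphs of its singular fibres. We put
$$\kappa(C)=\omega_{X/C}^2,\qquad \lambda(C)=\deg_C\lambda,\qquad \delta(C)=\sum_e m_e,\qquad \nu(C)=\sum_e\frac1{m_e},$$
where $e$ runs through all nodes of all fibres. Noether's formula reads $12\lambda(C)=\kappa(C)+\delta(C)$.

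We recall Zhang's invariant of a graph $\Gamma$. Let $\ell$ be the total length and $r(x,y)$ the effective resistance. Put $K_v=2g_v-2+\operatorname{val}(v)$ and
$$\theta=\sum_{v,w}K_vK_w\,r(v,w),\qquad \tau=\frac14\int_\Gamma\Big(\frac{\partial}{\partial x}r(x,v)\Big)^2dx .$$
The number $\tau$ does not depend on $v$. It equals $\ell/4$ for a segment and $\ell/12$ for a circle. By a formula of Cinkir [Ci], the invariant $\lambda(\Gamma)$ of [Zh] is given by
$$12\lambda(\Gamma)=\kappa(\Gamma)+\ell,\qquad\text{where}\quad \kappa(\Gamma)=\frac{36(g-1)\tau+3\theta-(g-1)\ell}{4g+2}.$$
It is homogeneous of degree one in the edge lengths. It is continuous when lengths tend to zero, the limit being the invariant of the contracted graph.

For a segment with vertices of genus $i$ and $g-i$ the formula gives
$$(2g+1)\,\kappa(\Gamma)=\big(12i(g-i)-2g-1\big)\,\ell.\tag{1}$$
For a circle with vertices $v_i$ of genus $g_i$ it gives
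$$(2g+1)\,\kappa(\Gamma)=(g-1)\,\ell+12\sum_{i<j}g_ig_j\,r(v_i,v_j).\tag{2}$$

We use two known facts about the metric which Hain and Reed [HR] attach to the Ceresa cycle.

(i) It is a smooth hermitian metric on $\lambda^{8g+4}$ over the moduli stack of smooth curves, and its curvature is semipositive ([HR], [Ha]).

(ii) Consider a stable curve over a disk, smooth outside $0$, with graph $\Gamma$. If $s$ generates $\lambda^{8g+4}$ at $0$, then by [JS]
$$\lim_{t\to0}\ \frac{-\log\|s(t)\|}{\log|t|}=(8g+4)\lambda(\Gamma).$$

So the curvature current of this metric on $C$ is positive, with point masses $(8g+4)\lambda(\Gamma_t)$. This gives Zhang's inequality $\lambda(C)\ge\sum_t\lambda(\Gamma_t)$, or equivalently
$$\kappa(C)\ge\sum_t\kappa(\Gamma_t).\tag{3}$$

The next lemma is in the spirit of the positivity of height jumps [BHJ].

**2.1 Lemma.** *One has $\kappa(\Gamma)\ge\sum_S\kappa(\Gamma_S)$, where $S$ runs through the classes of $\Gamma$.*

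*Proof.* We fix the combinatorial graph and write $\Lambda(m)$ for $(8g+4)\lambda(\Gamma)$ as a function of the vector $m$ of edge lengths. By homogeneity and continuity it suffices to prove
$$\Lambda(m+m')\ge\Lambda(m)+\Lambda(m')$$
for vectors of positive integers.

In the versal deformation of the central fibre we take a unit polydisk whose coordinates $t_e$ are smoothing parameters of the nodes. Let $s$ generate $\lambda^{8g+4}$ on it. By (i), $u=-\log\|s\|$ is plurisubharmonic where all $t_e\ne0$. Hence
$$U(x)=\max\{u(t);\ -\log|t_e|=x_e\}$$
is convex on the positive orthant.

Fix $x$ and a point $c$ of the corresponding torus. The function
$$u\big((c_et^{m_e})_e\big)-\Lambda(m)\log|t|$$
is subharmonic for $0<|t|\le1$, and by (ii) it is $o(\log|t|)$ at the origin. By the maximum principle it is at most $U(x)$. This holds for every $c$, so $U(x+\rho m)\le U(x)-\rho\Lambda(m)$ for $\rho\ge0$. Fact (ii) for a single $c$ gives an asymptotic lower bound, and we obtain
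$$\lim_{\rho\to\infty}U(x+\rho m)/\rho=-\Lambda(m).$$
The claim now follows from the convexity of $U$. $\square$

**2.2 Proposition.** *In each of the cases (a), (b), (c) there is a constant $c>1$, depending only on $g$, such that*
$$\kappa(C)\ge 3c\,\nu(C).$$
*In case (c) we assume here that the general fibre is hyperelliptic. In case (a) one can take $c=(19g-43)/(18g+9)$.*

*Proof.* By (3) and Lemma 2.1 it suffices to treat a single class $S$. We put
$$Q=\frac{(2g+1)\,\kappa(\Gamma_S)}{3\sum_{e\in S}1/m_e}$$
and we need a lower bound for $Q$ which exceeds $2g+1$.

For a bridge, (1) gives $Q\ge(10g-13)/3$. Otherwise let $l$ be the number of edges of $S$ and $\ell$ their total length. Lemma 1.1 gives $\ell\ge n$. Two points which cut the circle into arcs of lengths $a,b$ have resistance $ab/(a+b)$. This is increasing in $a$ and $b$.

For $l=1$, formula (2) gives $Q\ge3g-3$.

For $l=2$ we have $g_1g_2\ge g-2$. The resistance is at least $2/3$ and $\sum1/m_e\le3/2$. If $\ell\ge4$, these bounds improve to $3/4$ and $4/3$. In the hyperelliptic case both lengths are at least $2$, and both bounds improve to $1$.

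For $l\ge3$ we use $g_ig_j\ge g_i+g_j-1$ and $\sum_{k=1}^{l-1}k(l-k)/l=(l^2-1)/6$. This gives
$$12\sum_{i<j}g_ig_j\,r(v_i,v_j)\ge(l^2-1)(2g-2-l)$$
and hence
$$3Q\ge g-1+(l-1/l)(2g-2-l).$$
The right hand side increases with $l$ in the range $l\le g-1$.

If $l=3$ and $\ell\ge4$, we use instead that each resistance is at least $3/4$, that $\sum_{i<j} g_ig_j\ge2g-5$, and that $\sum1/m_e\le5/2$.

We collect the results.

| class | lower bound for $Q$ | exceeds $2g+1$ for |
|---|---|---|
| bridge | $(10g-13)/3$ | $g\ge5$ |
| $l=1$ | $3g-3$ | $g\ge5$ |
| $l=2$ | $(22g-38)/9$ | $g\ge12$ |
| $l=2,\ \ell\ge4$ | $(13g-22)/4$ | $g\ge6$ |
| $l=2$, hyperelliptic | $(16g-28)/3$ | $g\ge4$ |
| $l=3$ | $(19g-43)/9$ | $g\ge53$ |
| $l=3,\ \ell\ge4$ | $(44g-98)/15$ | $g\ge9$ |
| $l\ge4$ | $(17g-47)/6$ | $g\ge11$ |

All three cases can be read off. In case (a) the smallest entry is $(19g-43)/9$. $\square$

Formulas (1), (2), (3) and Lemma 2.1 also give $(2g+1)\kappa(C)\ge(g-1)\delta(C)$. By Noether's formula this is the slope inequality of Cornalba–Harris and Xiao,
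$$\kappa(C)\ge\frac{4(g-1)}g\,\lambda(C).\tag{4}$$

## 3. A canonical class inequality

We need the following known results.

(A) Let $Z$ be a normal projective variety which is not uniruled, and let $H$ be ample. Then $\Omega^1_Z$ is nef on a general complete intersection curve of members of $|kH|$, for suitable large $k$ (Miyaoka [Mi3]).

(B) Let $Y$ be smooth and projective of dimension $d+1$. Let $N_1,\dots,N_d$ be nef divisors whose product is numerically nontrivial. If a torsion free sheaf $G$ of rank $r$ is semistable for this product, then
$$\big(2r\,c_2(G)-(r-1)c_1(G)^2\big)N_2\cdots N_d\ge0.$$
This is Bogomolov's inequality, see [Mi2], [La].

(C) Let $\Sigma$ be a smooth projective surface. No line bundle contained in $\Omega^1_\Sigma$ is big (Bogomolov). A rank two subsheaf $G\subset\Omega^1_\Sigma$ with big determinant satisfies $c_1(G)^2\le3c_2(G)$ ([Mi1], Remark 4.18).

**3.1 Theorem.** *Let $Z$ be a normal projective variety of dimension $d\ge1$ which is not uniruled. Let $Z\dashrightarrow\overline M_g(n)$ be a rational map whose image meets $M_g(n)$. For a general complete intersection curve $C$ as in (A) one has*
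$$\kappa(C)\le(2g-2)\,K_Z\cdot C+3\,\nu(C).$$

For $d=1$ we understand $C=Z$. The point of the theorem is that $K_Z\cdot C$ appears, instead of the much larger degree of $K_C$.

*Proof.* We first construct a sheaf whose Chern numbers express the inequality. Let $Z^\circ$ be the open set on which $Z$ is smooth, the map is defined, and the reduced discriminant divisor is smooth. Its complement has codimension at least two. So $C$ lies in $Z^\circ$, and it meets the discriminant transversally.

At a node, the stable curve $X\to Z^\circ$ has the equation $xy=z^m$, where $z$ is one of the coordinates of $Z^\circ$. This is a quotient by $\mu_m$, with
$$x=p^m,\qquad y=q^m,\qquad z=pq .$$
Let $\mathcal X$ be the smooth Deligne–Mumford stack defined by these charts. They show that $\Omega^1_{\mathcal X/Z^\circ}=I\omega$, where $I=(p,q)$ is the ideal of the nodes and $\omega$ is the pullback of $\omega_{X/Z^\circ}$.

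By Kresch and Vistoli [KV] there is a finite flat surjection $\pi:Y^\circ\to\mathcal X$ from a smooth quasi-projective variety. Choose a smooth projective compactification $Y$ of $Y^\circ$ with a morphism $h:Y\to Z$ and a morphism to the stable curve over $\overline M_g(n)$. Then $\omega$ extends to a nef class on $Y$, because the dualizing sheaf of the universal stable curve is nef. We extend $E=\pi^*\Omega^1_{\mathcal X}$ to a reflexive sheaf on $Y$. On $Y^\circ$ there is an exact sequence
$$0\longrightarrow h^*\Omega^1_Z\longrightarrow E\longrightarrow\pi^*(I\omega)\longrightarrow0.\tag{5}$$

By Bertini's theorem, $\Sigma=h^{-1}(C)$ is a smooth irreducible projective surface in $Y^\circ$. All intersection numbers below are taken on $\Sigma$. Put $b=K_Z\cdot C$. By (A) we have $b\ge0$. Hence
$$A=\omega+\frac b{H\cdot C}\,h^*H$$
is nef on $Y$. By (5), it is numerically equal to $c_1(E)$ on $\Sigma$. A node of thickness $m$ is a point of degree $1/m$ of the stack over $C$. So (5) gives
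$$A^2=\deg\pi\cdot\big(\kappa(C)+2(2g-2)b\big),\qquad c_2(E)=\deg\pi\cdot\big((2g-2)b+\nu(C)\big).$$
Thus we have to prove $A^2\le3c_2(E)$. We can assume $A^2>0$.

Let $G_1,\dots,G_s$ be the graded pieces of the Harder–Narasimhan filtration of $E$ on $Y$ for $A\cdot(h^*H)^{d-1}$. They do not depend on the choice of $C$. We denote their ranks by $r_i$ and write
$$D_i=c_1(G_i),\qquad D_i\cdot A=r_i\alpha_iA^2.$$
Then $\alpha_1>\dots>\alpha_s$ and $\sum r_i\alpha_i=1$. By (5) and (A), the quotient $G_s|_\Sigma$ is an extension of a quotient of $\pi^*(I\omega)$ by a quotient of a nef bundle. Hence $\alpha_s\ge0$.

Define $\varepsilon_i$ by $D_i^2-2c_2(G_i)=\varepsilon_iA^2$. Then $2c_2(E)=(1-\sum\varepsilon_i)A^2$, and it remains to show
$$\sum\varepsilon_i\le1/3 .$$
From (B) and the Hodge index theorem we get
$$\varepsilon_i\le\frac{D_i^2}{r_iA^2}\le r_i\alpha_i^2.\tag{6}$$
If $\alpha_1\le1/3$, then $\sum\varepsilon_i\le\alpha_1\le 1/3$. So assume $\alpha_1>1/3$. This forces $r_1\le2$.

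We claim that if $D_1^2>0$, then the natural map $G_1|_\Sigma\to\Omega^1_\Sigma$ is injective for general $C$. Indeed, $D_1$ is then big on $\Sigma$, so it has positive degree on a general fibre of $h$. The bundle $h^*\Omega^1_Z$ is trivial on this fibre. Hence $G_1$ is not generically contained in $h^*\Omega^1_Z$.

At a general point $y\in Y$, the space $G_1(y)\subset T_y^*Y$ therefore contains a covector $\eta_1$ which is nonzero on the fibre of $h$. If $r_1=2$, it also contains a covector $\eta_2\ne0$ coming from $Z$. The tangent plane of $\Sigma$ is the inverse image of the tangent line of $C$. As $C$ varies, the point $y$ and this line are general. So $\eta_1$, respectively $\eta_1\wedge\eta_2$, does not vanish on the tangent plane. This proves the claim.

Let $r_1=1$. The claim and (C) give $D_1^2\le0$, so $\varepsilon_1\le0$. From (6) we get
$$\sum\varepsilon_i\le\alpha_1(1-\alpha_1)\le1/4 .$$

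Let $r_1=2$, so that $1/3<\alpha_1\le1/2$. If $D_1^2\le0$, then $\varepsilon_1\le0$ by (6). Otherwise the claim and (C) give $\varepsilon_1\le D_1^2/(3A^2)\le\frac43\alpha_1^2$. In both cases
$$\sum\varepsilon_i\le\tfrac43\alpha_1^2+(1-2\alpha_1)^2 .$$
The right hand side is convex in $\alpha_1$ and equals $1/3$ at $\alpha_1=1/4$ and at $\alpha_1=1/2$. So it is at most $1/3$ in our range. $\square$

## 4. Subvarieties of the moduli space

We now prove the Main Theorem, in a quantitative form. Let $c>1$ be the constant of Proposition 2.2 and put
$$\eta=\frac2g\Big(1-\frac1c\Big).$$
In case (a) we have $\eta=\dfrac{2(g-52)}{g(19g-43)}$.

**4.1 Theorem.** *Let $V\subset M_g(n)$ be an irreducible subvariety of dimension $d\ge1$ in one of the cases (a), (b), (c). Let $Z_0$ be a resolution of its closure in $\overline M_g(n)$. Then*
$$\operatorname{vol}(K_{Z_0})\ge\eta^d\,(\lambda^d\cdot Z_0)>0 .$$

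*Proof.* The class $\lambda$ is the pullback of an ample class on the Satake compactification of $A_g$. By Torelli's theorem it is nef and big on $Z_0$. This gives the strict inequality.

Let $Z$ and $C$ be as in Theorem 3.1, where the general point of $Z$ is mapped into $V$. That theorem, Proposition 2.2 and (4) give
$$(2g-2)\,K_Z\cdot C\ge\kappa(C)-3\nu(C)\ge\Big(1-\frac1c\Big)\frac{4(g-1)}g\,\lambda(C).$$
In other words,
$$K_Z\cdot C\ge\eta\,\lambda(C).\tag{7}$$

First we apply this to an elliptic curve $Z$. It shows that every such map from an elliptic curve is constant. Since $\mathbb P^1$ is covered by an elliptic curve, $Z_0$ is not uniruled. Hence $K_{Z_0}$ is pseudoeffective [BDPP].

Fix an ample divisor $H_0$ on $Z_0$ and a rational number $\epsilon>0$. Choose an effective $\mathbb Q$-divisor $\Delta\sim_{\mathbb Q}\epsilon H_0$ such that $(Z_0,\Delta)$ is Kawamata log terminal. The divisor $K_{Z_0}+\Delta$ is big. By [BCHM] the pair has a log canonical model $Z$. This is a normal projective variety birational to $Z_0$. On it, $L=K_Z+\Delta_Z$ is ample, $\Delta_Z$ is effective, and
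$$L^d=\operatorname{vol}(K_{Z_0}+\epsilon H_0).$$

We apply (7) to a general complete intersection curve $C$ for a multiple of $L$. We have $L\cdot C\ge K_Z\cdot C$. On a common resolution of $Z$ and $Z_0$, both $L$ and $\lambda$ are nef. The Khovanskii–Teissier inequality gives
$$L^d\ge\eta\,\lambda\cdot L^{d-1}\ge\eta\,(\lambda^d)^{1/d}\,(L^d)^{(d-1)/d}.$$
Therefore $\operatorname{vol}(K_{Z_0}+\epsilon H_0)\ge\eta^d\lambda^d$. We let $\epsilon$ tend to zero and use the continuity of the volume. $\square$

For $d=1$ the theorem says $2\gamma-2\ge\eta\deg\lambda$. This completes the proof of the Main Theorem.

The Bombieri–Lang conjecture states that the rational points of a positive dimensional variety of general type over a number field are not Zariski dense. A proof has recently been announced; see the statement quoted in [RD], Theorem 2.1. We have not checked it and keep it as a hypothesis.

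**4.2 Corollary.** *Assume the Bombieri–Lang conjecture. Let $K$ be a number field and let $n\ge3$. In the cases (a) and (b), there are up to $\overline K$-isomorphism only finitely many curves of genus $g$ over $K$ whose Jacobian has all its $n$-torsion points rational over $K$. For hyperelliptic curves this holds for all $g\ge5$.*

*Proof.* We may enlarge $K$ so that it contains the $n$-th roots of unity. Such curves give $K$-rational points of $M_g(n)$. A component of positive dimension of the Zariski closure of these points would be of general type by Theorem 4.1, contrary to the conjecture. $\square$

## 5. Numbers whose differences are squares

In the notation of [FM], a cuboid gives four numbers $0,\ W_1^2,\ Z_2^2,\ C^2$ all of whose differences are squares. The variety of such quadruples is the quotient of the box variety which is identified with a Kummer surface in [FM], Sect. 5.

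More generally, let $\mathcal D_N$ be the variety with homogeneous coordinates $Y_{ij}\ne0$, $1\le i<j\le N$, and relations
$$Y_{ij}^2+Y_{jk}^2=Y_{ik}^2\qquad(i<j<k).$$
It describes systems of $N$ distinct numbers all of whose differences are squares.

**5.1 Theorem.** *For odd $N\ge11$, every irreducible subvariety of $\mathcal D_N$ of positive dimension is of general type. In particular, let $u_1,\dots,u_{11}$ be distinct elements of a complex function field of genus $\le1$, all of whose differences are squares. Then all quotients $(u_i-u_1)/(u_2-u_1)$ are constant.*

*Proof.* Write $N=2g+1$. Let $U$ be the space of tuples of distinct numbers $u_1=0,\ u_2=1,\ u_3,\dots,u_N$. The equations $u_j-u_i=Y_{ij}^2/Y_{12}^2$ define an unramified covering $\mathcal D_N\to U$. Since $U$ is the complement of a hyperplane arrangement, this is the covering with group $H_1(U,\mathbb Z/2)$.

We consider over $U$ the family
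$$y^2=(x-u_1)\cdots(x-u_N).$$
Its monodromy is trivial modulo $2$. The kernel of $\mathrm{Sp}(2g,\mathbb Z/4)\to\mathrm{Sp}(2g,\mathbb Z/2)$ is an elementary abelian $2$-group. So the monodromy modulo $4$ factors through $H_1(U,\mathbb Z/2)$ and becomes trivial on $\mathcal D_N$.

We obtain a morphism with finite fibres from $\mathcal D_N$ to the hyperelliptic locus of $M_g(4)$. A generically finite cover of a variety of general type is of general type. Hence case (c) of the Main Theorem applies. $\square$
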